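\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\lv}{\mathfrak{l}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\sm}{\mathfrak{s}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spl}{\mathfrak{sl}}
\newcommand{\syp}{\mathfrak{sp}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\psl}{\mathfrak{psl}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\sq}{\mathfrak{sq}}
\newcommand{\psq}{\mathfrak{psq}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\gE}{\mathrm{E}}
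\newcommand{\gF}{\mathrm{F}}
\newcommand{\hf}{\tfrac12}

\begin{document}

\begin{center}
{\Large\bf The projective unitary dual of all simple Lie superalgebras\\[3pt]
via plaquette constraints, oscillators and a Casimir inequality}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{1em}

\noindent{\bf Abstract:} G\"unaydin and Volin determined the unitary dual of the real forms of $\spl(n|m)$. We extend their theorem to every real form of every finite-dimensional simple Lie superalgebra with non-zero odd part, and from ordinary to projective representations. Continuous weights are included and all conditions are explicit. For $\osp(N|2n,\R)$ with $N\geq3$ and for $\osp(2n^*|N)$, the whole dual is realised in deformed Fock spaces, as G\"unaydin and Volin expected. For $\osp(1|2n,\R)$ we prove for all $n$ the list of Dobrev, Zhang and Salom, for which they gave complete proofs up to $n=4$. For the queer superalgebra $\psq(n)$, the continuous series of projective representations ends at the largest critical point of a polynomial of degree $n$. This unitarity bound is in general irrational.

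\section*{Notations}
\begin{tabular}{rl}
Cartan subalgebra, maximal compact subalgebra (complexified): & $\hh$, $\kk$\\
Root vector, element of $\hh$ dual to the root $\alpha$: & $e_\alpha$, $\st_\alpha$\\
Irreducible module of highest weight $\Lambda$: & $L(\Lambda)$\\
Dominant weight of $\gl(n)$: & $\lambda=(\lambda_1\geq\ldots\geq\lambda_n)$\\
Associated partition, its number of non-zero rows: & $\mu_i=\lambda_i-\lambda_n$, $\ell(\mu)$\\
Allowed values of a continuous label: & $\W_n(\mu)=\{\ell(\mu),\ldots,n-1\}\cup(n-1,\infty)$\\
Number of colours, sum over colours: & $P$, $a^\dagger\cdot f$
\end{tabular}

\tableofcontents

\section{Introduction}

The symmetries of a quantum system act on its states by projective unitary representations, and lists of such representations have long been among the basic tools of physics. The positive-energy representations of the four-dimensional conformal group were found by Mack \cite{Mack}, and the unitary highest-weight modules of all simple Lie groups by Enright, Howe and Wallach \cite{EHW} and by Jakobsen \cite{Jak83}. For a Lie group these form only a small part of the unitary dual. Supersymmetry forces the energy to be positive, so for Lie superalgebras one can hope to find the whole dual.

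The superconformal algebras in three to six dimensions were studied first \cite{DP,Min,Dob}, and their multiplets are tabulated in \cite{CDI}. In arbitrary rank, oscillators give the representations with integer or half-integer weights; see \cite{GH,GS,NF,Salom} for the orthosymplectic series. Jakobsen's memoir \cite{Jak94} presented a classification, with continuous weights, for all basic classical superalgebras. Its list for $\su(p,q|m)$ was later found to be incorrect \cite{GV}, and a gap in its argument is described in \cite{Sch}. The correct list for this series is due to G\"unaydin and Volin \cite{GV}, and other proofs were given recently by Schmidt \cite{Sch} and by Gould, Pulemotov, Rasmussen and Zhang \cite{GPRZ}. Both \cite{GV} and \cite{Sch} leave the other superalgebras for future work.

For $\osp(1|2n,\R)$, a list was proposed by Dobrev and Zhang \cite{DZ} and amended by Dobrev and Salom, who sketched a general argument and proved the cases $n=3,4$ \cite{DS1,DS2}. The modules with a one-dimensional lowest level were settled for all $n$ in \cite{LSV}. Beyond the basic classical algebras, Neeb and Salmasian \cite{NS} showed that the strange and Cartan series have no ordinary unitary representations. Central extensions change this: the compact queer superalgebra has an extension that does have unitary representations \cite{AN}. We know of no classification of them.

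The goal of this paper is to find all irreducible projective unitary representations of all simple Lie superalgebras. The outcome is Theorem~\ref{th:main}. We take the series $\su(p,q|m)$ from \cite{GV} and prove every other case. The results for superconformal algebras agree with the known ones. We make no use of \cite{Jak94} and have not compared its lists with ours item by item. The objections quoted above concern its treatment of $\su(p,q|m)$, and the queer series lies outside its scope.

Section~\ref{sec:defs} lists the algebras that have non-trivial representations and introduces a Casimir identity. Section~\ref{sec:nec} derives necessary conditions, in most cases from the plaquette constraints of \cite{GV}. Section~\ref{sec:osc} constructs some basic orthosymplectic modules from oscillators. Section~\ref{sec:suf} proves that the necessary conditions are sufficient and states the classification theorems. The appendix justifies the list of algebras.

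\section{Definitions and first properties}\label{sec:defs}

\subsection{Projective unitary representations}

As in \cite{GV}, a real form of a complex Lie superalgebra is encoded by a $*$-operation. This is an antilinear, parity-preserving involution with $[x,y]^*=[y^*,x^*]$. We call $x$ Hermitian if $x^*=x$. A $\Z_2$-graded module is \emph{unitary} if it has a positive-definite Hermitian form for which the even and odd parts are orthogonal and $\langle xv,w\rangle=\langle v,x^*w\rangle$. Irreducibility is meant in the graded sense, and we identify modules that differ by a change of parity.

Let $\sm$ be a finite-dimensional simple $*$-superalgebra with $\sm_{\bar1}\neq0$.\footnote{A simple real superalgebra may also be a complex one viewed as real. Its complexification is a sum of two commuting ideals exchanged by $*$, and so is the universal central extension. Then $[x,x^*]=0$ for odd $x$ in either ideal, so all unitary modules are trivial.} A \emph{projective unitary representation} of $\sm$ is a unitary module of its universal even central extension $\hat\sm$, to which $*$ lifts uniquely. The \emph{projective unitary dual} consists of the irreducible ones on which the maximal compact subalgebra $\kk$ acts locally finitely. This is the usual setting of Harish-Chandra modules. Like \cite{GV}, we do not discuss integration to supergroups.

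\subsection{Algebras with non-trivial representations}

The superalgebra $\qq(n)$ is spanned by even elements $\gE(a)$ and odd elements $\gF(x)$, with $a,x\in\gl(n)$ and
\begin{equation}\label{eq:queer}
[\gE(a),\gE(b)]=\gE([a,b]),\qquad [\gE(a),\gF(x)]=\gF([a,x]),\qquad [\gF(x),\gF(y)]=\gE(xy+yx).
\end{equation}
The condition $\operatorname{tr}x=0$ defines the ideal $\sq(n)$, and $\psq(n)=\sq(n)/\CC\gE(1)$ is simple for $n\geq3$. The \emph{compact} $*$-operation is $\gE(a)^*=\gE(a^\dagger)$, $\gF(x)^*=\gF(x^\dagger)$.

The other algebras that we need are in Table~\ref{tab}. The last four are the exceptional superconformal algebras \cite{Nahm,Parker}. The real even part of $F(4)_{\rm I}$ is $\spl(2,\R)\oplus\so(7)$, and that of $F(4)_{\rm II}$ is $\so(2,5)\oplus\su(2)$.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|l|l|l|}
\hline
$\g$ & $\kk$ & weight $\Lambda$ & $(\Lambda,\Lambda)$ & roots of $\g_{1/2}$\\ \hline
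$\osp(N|2n,\R)$ & $\gl(n)\oplus\so(N)$ & $(\lambda;h)$ & $\sum\lambda_i^2-\sum h_a^2$ & $\delta_i\pm\epsilon_a$; $\delta_i$ if $N$ is odd\\
$\osp(2n^*|N)$, $N$ even & $\gl(n)\oplus\syp(N)$ & $(\lambda;h)$ & $\sum\lambda_i^2-\sum h_a^2$ & $\delta_i\pm\epsilon_a$\\
$D(2,1;s)$ & $\CC\oplus\spl(2)\oplus\spl(2)$ & $(E;j;J)$ & $E^2+sj^2-(1+s)J^2$ & $(\hf;\pm\hf;\pm\hf)$\\
$G(3)$ & $\CC\oplus G_2$ & $(E;h)$ & $E^2-\frac14|h|^2$ & $(\hf;w)$, $w$ a weight of $\mathbf 7$\\
$F(4)_{\rm I}$ & $\CC\oplus\so(7)$ & $(E;h)$ & $E^2-\frac13\sum h_a^2$ & $(\hf;\pm\hf,\pm\hf,\pm\hf)$\\
$F(4)_{\rm II}$ & $\CC\oplus\so(5)\oplus\spl(2)$ & $(E;a,b;J)$ & $E^2+a^2+b^2-3J^2$ & $(\hf;\pm\hf,\pm\hf;\pm\hf)$\\ \hline
\end{tabular}
\caption{\label{tab}Here $(\lambda;h)=\sum\lambda_i\delta_i+\sum h_a\epsilon_a$. Weights of $\so$ and $\syp$ are given in orthogonal coordinates, $j$ and $J$ are spins, and the short roots of $G_2$ have length one. The parameter $s$ is real, with $s\geq-\frac12$ and $s\neq0$.}
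\end{table}

Let $\sH\in\hh$ be the element with eigenvalue $E$, or $\frac12\sum\lambda_i$ in the first two rows. It defines a grading
\[
\g=\g_{-1}\oplus\g_{-1/2}\oplus\kk\oplus\g_{1/2}\oplus\g_1,
\]
in which $\g_{\pm1/2}$ make up the odd part. The table also fixes an invariant supersymmetric form $B$ on $\g$, and $\st_\alpha$ is dual to $\alpha$ with respect to $B$.

\begin{proposition}\label{prop:list}
Every non-trivial irreducible unitary $\hat\sm$-module factors through a quotient of $\hat\sm$ that is $*$-isomorphic to $\su(p,q|m)$, to compact $\sq(n)$ with $n\geq3$, or to an algebra of Table~\ref{tab}. In the last case $\kk$ is compact, $e_\alpha^*$ has weight $-\alpha$, and the root vectors of $\g_{>0}$ can be normalised by $B(e_\alpha^*,e_\alpha)=-1$. For odd $\alpha$ this means $[e_\alpha,e_\alpha^*]=\st_\alpha$.
\end{proposition}

The proof is in Appendix~\ref{app}. It adapts the method of \cite{NS} to central extensions and exceptional algebras.

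\subsection{Highest weights and the Casimir identity}

Let $\g$ be in Table~\ref{tab}. The element $\sH$ is a positive multiple of $\sum\st_\alpha=\sum[e_\alpha,e_\alpha^*]$, summed over the roots of $\g_{1/2}$. It is therefore non-negative in any unitary module. In a member of the unitary dual, $\sH$ is diagonalisable and its eigenvalues differ by half-integers, so there is a lowest one. Its eigenspace contains an irreducible $\kk$-module $U_0$ annihilated by $\g_{<0}$.

The representation is then the irreducible quotient $L(\Lambda)$ of the induced module $M(\Lambda)=\mathcal U(\g_{>0})\otimes U_0$, where $\Lambda$ is the highest weight of $U_0$. From now on $\Lambda$ is real, and dominant integral for $\kk$. Every such $L(\Lambda)$ has a non-degenerate invariant Hermitian form that is positive on $U_0$, and this form is unique up to scale. We call $\Lambda$ \emph{unitary} if the form is positive-definite. A sum of unitary weights is unitary, as one sees by tensoring highest-weight vectors.

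Take as positive roots those of $\kk$ together with the roots of $\g_{<0}$. Put $\rho=\rho_{\bar0}-\rho_{\bar1}$ and $c(\nu)=(\nu,\nu+2\rho)$. On a vector $w$ of $\kk$-type $\nu$, the quadratic Casimir acts as $c(\nu)-2\sum e_\alpha e_\alpha^*$, with the sum over the roots of $\g_{>0}$. It also acts as the scalar $c(\Lambda)$. So in both $M(\Lambda)$ and $L(\Lambda)$,
\begin{equation}\label{eq:cas}
\big(c(\nu)-c(\Lambda)\big)\,w=2\sum_\alpha e_\alpha e_\alpha^*w,\qquad
\big(c(\nu)-c(\Lambda)\big)\langle w,w\rangle=2\sum_\alpha\langle e_\alpha^*w,e_\alpha^*w\rangle .
\end{equation}
Even and odd roots enter with the same sign. This gives a super version of the criterion of Parthasarathy \cite{Par} and of \cite{EHW}. Closely related criteria are used in \cite{Sch,SchB,GPRZ}.

\begin{proposition}\label{prop:crit}
If $c(\nu)\geq c(\Lambda)$ for every $\kk$-type $\nu$ of $L(\Lambda)$, then $\Lambda$ is unitary.
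\end{proposition}
\begin{proof}
We use induction on the eigenvalue of $\sH$. Different isotypic components are orthogonal, so it is enough to consider a vector $w\neq0$ of one type above the lowest level. Since the form is non-degenerate, some $e_\alpha^*w$ is non-zero. By induction, the right-hand side of the second identity in \eqref{eq:cas} is positive. Hence $\langle w,w\rangle>0$.
\end{proof}

\section{Necessary conditions for unitarity}\label{sec:nec}

\subsection{Plaquette constraints}\label{sec:plaq}

Let $\alpha_1,\ldots,\alpha_r$ be isotropic roots of $\g_{1/2}$, and let $\lv$ be the subalgebra generated by $\hh$ and the $e_{\alpha_i},e_{\alpha_i}^*$. In each sequence used below, the simple roots of $\lv$ are $-\alpha_1$ and the distinct differences $\alpha_i-\alpha_{i+1}$. The root $-\alpha_i$ becomes simple after the odd reflections in $-\alpha_1,\ldots,-\alpha_{i-1}$. Under these reflections the highest weight of an irreducible $\lv$-module changes by the usual rule
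\begin{equation}\label{eq:refl}
\Lambda_0=\Lambda,\qquad f_i=2(\Lambda_{i-1},\alpha_i),\qquad \Lambda_i=\Lambda_{i-1}+\theta_i\alpha_i,
\end{equation}
where $\theta_i=1$ if $f_i\neq0$ and $\theta_i=0$ otherwise. The highest-weight vector $v_{i-1}$ of weight $\Lambda_{i-1}$ is annihilated by $e_{\alpha_i}^*$, so $2\|e_{\alpha_i}v_{i-1}\|^2=f_i\|v_{i-1}\|^2$. Unitarity thus requires $f_i\geq0$ for all $i$. These are the plaquette constraints of \cite{GV}.

\paragraph{Orthosymplectic algebras with $N\geq2$.} Take $\alpha_i=\delta_i+\epsilon_1$ for $1\leq i\leq n$, and put $\beta=\lambda_n-h_1$. Then
\[
\hf f_i=\beta+\mu_i-(\theta_1+\ldots+\theta_{i-1}).
\]
If no $f_i$ vanishes, $f_n>0$ gives $\beta>n-1$. If $f_k$ is the first to vanish, then $\beta+\mu_k=k-1$ and $0\leq\frac12f_n\leq-\mu_k$. So $\mu_k=0$ and $\beta=k-1\geq\ell(\mu)$. In both cases
\begin{equation}\label{eq:necN}
\lambda_n-h_1\in\W_n(\mu).
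\end{equation}
For $\osp(2|2n,\R)$ the charge $h=h_1$ is any real number. We may also replace $\epsilon_1$ by $-\epsilon_1$, which gives
\begin{equation}\label{eq:nec2}
\lambda_n-h\in\W_n(\mu)\quad\text{and}\quad\lambda_n+h\in\W_n(\mu).
\end{equation}

\paragraph{$G(3)$, $F(4)_{\rm I}$, and $D(2,1;s)$ with $s<0$.} We use only the highest root $\xi$ of $\g_{1/2}$, and obtain
\begin{equation}\label{eq:necxi}
(\Lambda,\xi)\geq0 .
\end{equation}

\paragraph{$D(2,1;s)$ with $s>0$.} Take $\alpha_1=(\hf;\hf;\hf)$ and $\alpha_2=(\hf;-\hf;\hf)$, and put $s\beta=E-sj-(1+s)J$. Then $f_1=s(\beta+2j)$ and $f_2=s(\beta-\theta_1)$. The constraints are equivalent to
\begin{equation}\label{eq:necD}
\beta\geq1\qquad\text{or}\qquad\beta=j=0 .
\end{equation}

\paragraph{$F(4)_{\rm II}$.} Take $\alpha_1,\ldots,\alpha_4=(\hf;\pm\hf,\pm\hf;\hf)$, with signs $++$, $+-$, $-+$, $--$ in this order. With $\beta=E-a-b-3J$ we find
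\[
f_1=\beta+2a+2b,\quad f_2=\beta+2a-\theta_1,\quad f_3=\beta+2b-\theta_1-2\theta_2,\quad f_4=\beta-2\theta_1-\theta_2-\theta_3 .
\]
The condition $f_4\geq0$ gives $\beta\geq0$. If $\theta_1=0$, then $\beta=a=b=0$. If $\theta_1=1$, then $\beta\geq2$, so $\theta_2=1$ and $\beta\geq3$. Now $\theta_3=0$ forces $\beta=3$ and $b=0$, while $\theta_3=1$ forces $\beta\geq4$. Conversely, all $f_i$ are non-negative in these three cases. The constraints are therefore equivalent to
\begin{equation}\label{eq:necF}
\beta\geq4,\qquad\text{or}\qquad\beta=3,\ b=0,\qquad\text{or}\qquad\beta=a=b=0 .
\end{equation}

\subsection{$\osp(1|2n,\R)$}\label{sec:nec1}

This algebra has no isotropic roots, so we use \eqref{eq:cas} instead. With $V=\CC^n$, we have
\[
M(\Lambda)\simeq S(S^2V)\otimes\textstyle\bigwedge V\otimes U_0
\]
as a $\gl(n)$-module. Its types are $\nu_i=\lambda_n+\kappa_i$, where $\kappa\supset\mu$ is a partition with at most $n$ rows. Since $c(\nu)=\sum\nu_i(\nu_i+1-2i)$,
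\begin{equation}\label{eq:box}
c(\nu)-c(\Lambda)=\sum_{(i,j)\in\kappa/\mu}2(\lambda_n+j-i),
\end{equation}
where $(i,j)$ denotes the box in row $i$ and column $j$.

Put $\ell=\ell(\mu)$ and $\beta=2\lambda_n-\ell$. For $0\leq r\leq n-\ell$, let $\kappa^r$ be $\mu$ with $r$ boxes added to its first column. By the Littlewood--Richardson rule, this type occurs exactly once in $M(\Lambda)$, and it comes from $\bigwedge^rV\otimes U_0$. Call this component $U_r$. The form on $U_r$ is definite or zero, and the value of \eqref{eq:box} on it is
\[
d_r=r(\beta-\ell-r+1).
\]
By the Pieri rule, $\g_{-1/2}$ removes one box and $\g_{-1}$ removes two boxes from different columns. The result must still contain $\mu$. Hence $\g_{-1/2}U_r\subset U_{r-1}$ and $\g_{-1}U_r=0$.

Suppose that $U_{r-1}$ is positive-definite and $d_r\neq0$. For $0\neq w\in U_r$, the first identity in \eqref{eq:cas} shows that some $e_\alpha^*w$ is non-zero. The second then shows that $\langle w,w\rangle$ has the sign of $d_r$. If $\beta\notin\W_n(\mu)$, the sequence $d_1,\ldots,d_{n-\ell}$ has a non-positive term, and the first such term is negative. This gives a vector of negative norm. Unitarity therefore requires
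\begin{equation}\label{eq:nec1}
2\lambda_n-\ell(\mu)\in\W_n(\mu).
\end{equation}

\subsection{$\sq(n)$}\label{sec:necq}

Here $\kk=\gl(n)$ is the whole even part, so the members of the unitary dual are finite-dimensional. Such a module has a real dominant highest weight $\lambda$. On the highest-weight space, the operators $\gF(x)$ with $x$ diagonal and traceless generate a Clifford algebra:
\[
\gF(x)^2=q_\lambda(x)\equiv\sum_i\lambda_ix_i^2 .
\]
This space is the irreducible graded Clifford module, which is unique up to parity. So $\lambda$ determines the module $L(\lambda)$. For real $x$ the operator $\gF(x)$ is Hermitian, and unitarity requires
\begin{equation}\label{eq:necq}
q_\lambda\geq0\quad\text{on the hyperplane}\quad \Pi=\{x\in\R^n:\ \textstyle\sum x_i=0\}.
\end{equation}
In particular $\lambda_i+\lambda_j\geq0$ for $i\neq j$.

Suppose that $\lambda_i=\lambda_{i+1}$, and write $\gE_{ij},\gF_{ij}$ for the generators attached to matrix units. The highest-weight space is annihilated by $\gE_{i+1,i}$ and preserved by $\gF_{ii}-\gF_{i+1,i+1}$. It is therefore annihilated by their commutator $2\gF_{i+1,i}$. The bracket with $\gF_{i,i+1}$ now gives $\lambda_i+\lambda_{i+1}=0$. Hence $\lambda_i=0$, and $\lambda_i+\lambda_n\geq0$ gives $\lambda_i=\ldots=\lambda_n=0$. We conclude that a unitary $\lambda$ is either a strict partition padded with zeros, or strictly decreasing and subject to \eqref{eq:necq}.

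\section{Oscillator modules of the orthosymplectic algebras}\label{sec:osc}

We use the standard realisations \cite{GH,GS}, written so as to cover both series. Take bosonic oscillators $a_i,b_i$ with $1\leq i\leq n$ and fermionic oscillators $f_u$ with $1\leq u\leq N$, each in $P$ colours. Let $G$ be the unit matrix for $\osp(N|2n,\R)$ and the standard symplectic matrix for $\osp(2n^*|N)$. With repeated indices summed, put
\begin{equation}\label{eq:osc}
Q_{iu}=a_i^\dagger\cdot f_u+G_{uv}\,b_i^\dagger\cdot f_v^\dagger .
\end{equation}
Then $[Q_{iu},Q_{jv}^\dagger]=\delta_{uv}\gE_{ij}+\delta_{ij}\mathrm J_{vu}$, where
\[
\gE_{ij}=a_i^\dagger\cdot a_j+b_i^\dagger\cdot b_j+P\delta_{ij},\qquad
\mathrm J_{vu}=f_v^\dagger\cdot f_u-G_{uu'}G_{vv'}\,f_{u'}^\dagger\cdot f_{v'} .
\]
The $\gE_{ij}$ and $\mathrm J_{vu}$ span $\kk$, the $Q_{iu}$ span $\g_{1/2}$, and the $Q_{iu}^\dagger$ generate $\g_{<0}$. For $\osp(N|2n,\R)$ there is also the singleton realisation $Q_{iu}=a_i^\dagger\psi_u$, with Hermitian $\psi_u$ obeying $\psi_u\psi_v+\psi_v\psi_u=\delta_{uv}$. In it $\gE_{ij}=a_i^\dagger a_j+\frac12\delta_{ij}$. We write $\mathbf 1=(1,\ldots,1)$.

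\begin{proposition}\label{prop:osc}
The following weights are unitary:
\begin{itemize}
\item[(a)] $(\mu+\beta\mathbf 1;0)$ for every $\beta\in\W_n(\mu)$;
\item[(b)] $(\mathbf 1;h)$, where $h$ is the highest weight of a constituent of $\bigwedge\CC^N$;
\item[(c)] for $\osp(N|2n,\R)$, the weights $(\frac12\mathbf 1;h)$, where $h$ is the highest weight of a spinor module.
\end{itemize}
\end{proposition}
\begin{proof}
In both realisations, each term of $Q_{iu}^\dagger$ contains a bosonic annihilation operator. So $\g_{<0}$ annihilates all states without bosons. This proves (b), with $P=1$, and (c).

Each term of the adjoint of \eqref{eq:osc} contains $a$ or $f$. So $\g_{<0}$ also annihilates all states built from $b^\dagger$ alone. If $P\geq\ell(\mu)$, a suitable product of leading minors of the matrix $b^\dagger$ is a $\gl(n)$ highest-weight polynomial $p_\mu(b^\dagger)$ of weight $\mu$. The state $p_\mu(b^\dagger)|0\rangle$ with $P=\beta$ proves (a) for integer $\beta$.

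For non-integer $\beta>n-1$, take $P=n$ and $\gamma=\beta-n>-1$. We use the deformed Fock space $\mathcal F_\gamma$ of \cite[Section 4]{GV}. It is a module of the $b$-oscillators with a Hermitian form for which $b$ and $b^\dagger$ are adjoint. It contains a vector $|\gamma\rangle=(\det b^\dagger)^\gamma|0\rangle$ with $b_i^\dagger\cdot b_j|\gamma\rangle=\gamma\delta_{ij}|\gamma\rangle$. For $\gamma>-1$ the form is positive-definite on $\CC[b^\dagger]|\gamma\rangle$.

Let $a$ and $f$ act on their ordinary Fock space. The state $p_\mu(b^\dagger)|\gamma\rangle$ is a highest-weight vector of the required weight. The $Q_{iu}$ contain no $b$, so the module that it generates stays in the positive-definite subspace.
\end{proof}

\section{Sufficient conditions and classification theorems}\label{sec:suf}

\subsection{$\osp(N|2n,\R)$ with $N\geq3$, and $\osp(2n^*|N)$}

Every dominant integral weight $h$ is a sum of weights $(1,\ldots,1,0,\ldots,0)$, of weights $(1,\ldots,1,-1)$ in the case of $\so(N)$ with $N$ even, and of at most one spinor weight in the case of $\so(N)$. Proposition~\ref{prop:osc}(b,c) then shows that $(h_1\mathbf 1;h)$ is unitary. Adding the weights of Proposition~\ref{prop:osc}(a), we reach every weight allowed by \eqref{eq:necN}. This proves the following.

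\begin{theorem}\label{th:N}
For $\osp(N|2n,\R)$ with $N\geq3$ and for $\osp(2n^*|N)$, the weight $(\lambda;h)$ is unitary if and only if $\lambda_n-h_1\in\W_n(\mu)$. All these modules are realised by oscillator bilinears in ordinary or deformed Fock spaces.
\end{theorem}

\subsection{$\osp(1|2n,\R)$ and $\osp(2|2n,\R)$}

Here Proposition~\ref{prop:osc} does not reach the whole continuous range, and we use Proposition~\ref{prop:crit}. Let $\kappa\supset\tau$ be partitions with $\ell(\kappa)\leq n$ and $\ell(\tau)\leq r$. In each column of $\kappa/\tau$, the occupied rows form an interval that starts no later than $r+1$ and ends no later than $n$. The mean of $2i$ over the column is thus at most $n+r+1$, and
\begin{equation}\label{eq:content}
\sum_{(i,j)\in\kappa/\tau}2(j-i)\ \geq\ (1-n-r)\,|\kappa/\tau| .
\end{equation}

\paragraph{The case $N=1$.} Let $\beta=2\lambda_n-\ell(\mu)$. Proposition~\ref{prop:osc}(a) with $\lambda_n=\ell(\mu)$ gives $\beta=\ell(\mu)$, and each added singleton weight raises $\beta$ by one. This covers the integers in $\W_n(\mu)$. For $\beta\geq n-1$, equations \eqref{eq:box} and \eqref{eq:content} give
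\[
c(\nu)-c(\Lambda)\geq(\beta-n+1)\,|\kappa/\mu|\geq0 .
\]
So \eqref{eq:nec1} is sufficient.

\paragraph{The case $N=2$.} Suppose that $\beta=\lambda_n-h$ and $\beta'=\lambda_n+h$ lie in $\W_n(\mu)$. Proposition~\ref{prop:osc}(a) gives $\beta=\beta'=\ell(\mu)$, and the two singletons add $(1,0)$ and $(0,1)$ to $(\beta,\beta')$. This covers the case where both are integers.

Otherwise, by the symmetry $h\to-h$, we may assume $\beta'>n-1$. Put $r=\beta$ if $\beta\leq n-1$, and $r=n$ if not. Then $r$ is an integer and $\beta\geq r-1$. Let $V_\pm$ be the span of the $e_{\delta_i\pm\epsilon_1}$, and let $X=(\bigwedge V_+)U_0\subset L(\Lambda)$. We label $\gl(n)$-types by partitions as in Section~\ref{sec:nec1}.

We claim that the types of $X$ have at most $r$ rows. Only $r=\beta\leq n-1$ needs proof. The space $X$ is the lowest eigenspace of $\sH-h/2$, with $h$ viewed as an operator. It is therefore an irreducible module of the centraliser $\lv=V_+^*\oplus\kk\oplus V_+$ of this operator. Changing $\beta'$ with $\beta$ and $\mu$ fixed shifts $\Lambda$ by a multiple of $(\mathbf 1;1)$. This weight is orthogonal to all roots of $\lv$, so $X$ is only twisted by a character.

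We may thus take $\beta'=r$ and use the realisation of Proposition~\ref{prop:osc}(a) with $r$ colours. There $V_+$ is spanned by the operators
\[
a_k^\dagger\cdot(f_1+\mathrm if_2)+b_k^\dagger\cdot(f_1^\dagger+\mathrm if_2^\dagger),
\]
for a suitable orientation of $\so(2)$. The combination $f_1+\mathrm if_2$ annihilates $U_0$ and anticommutes with $f_1^\dagger+\mathrm if_2^\dagger$. So the only bosons that occur in $X$ are the $b^\dagger$ in $r$ colours, which proves the claim.

Return to the original $\beta'$. As a $\kk$-module, $L(\Lambda)$ is a quotient of $\bigwedge V_-\otimes S(\g_1)\otimes X$. Each of its types is therefore reached from $\Lambda$ in three steps. Since
\[
c(\nu;h)=\sum\nu_i(\nu_i+2-2i)-h^2,
\]
a box $(i,j)$ contributes $2(\lambda_n+j-i)+1$ to $c$.
\begin{enumerate}
\item Inside $X$, we add $k_1$ boxes in distinct rows $i\leq r$ and raise $h$ by $k_1$. The row numbers sum to at most $k_1r-\frac12k_1(k_1-1)$. So $c$ grows by at least $2k_1(\beta-r+1)$.
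\item The factor $S(\g_1)$ adds $k_2$ boxes and does not change the charge. By \eqref{eq:content} and $2\lambda_n=\beta+\beta'$, the value of $c$ grows by at least $k_2\big[(\beta-r+1)+(\beta'-n+1)\big]$.
\item The factor $\bigwedge V_-$ adds $k_3$ boxes in distinct rows $i\leq n$ and lowers the charge $h+k_1$ by $k_3$. As in the first step, $c$ grows by at least $2k_3(\beta'+k_1-n+1)$.
\end{enumerate}
All three increments are non-negative, so Proposition~\ref{prop:crit} applies. We have proved the following.

\begin{theorem}\label{th:12}
For $\osp(1|2n,\R)$, the weight $\lambda$ is unitary if and only if $2\lambda_n-\ell(\mu)\in\W_n(\mu)$. For $\osp(2|2n,\R)$, the weight $(\lambda;h)$ is unitary if and only if both $\lambda_n-h$ and $\lambda_n+h$ lie in $\W_n(\mu)$.
\end{theorem}

In the labels $d=\frac12(\lambda_1+\lambda_n)$ and $a_k=\lambda_{n-k}-\lambda_{n-k+1}$, the first statement is the Dobrev--Zhang--Salom list \cite{DS2}.

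\subsection{$D(2,1;s)$, $G(3)$ and $F(4)$}

\paragraph{$G(3)$, $F(4)_{\rm I}$, and $D(2,1;s)$ with $s<0$.} In these cases the invariant form is negative-definite on the weights of $\kk'=[\kk,\kk]$, and $\kk'$ acts trivially on $\g_1$. Let $\nu$ be a type of energy $E+k/2$. As a $\kk'$-module, it occurs in $U_0\otimes\g_{1/2}^{\otimes p}$ for some $p\leq k$. The $\kk'$-Casimir, normalised to be positive, is largest on the Cartan component of this product, and that value increases with $p$. It enters $c$ with a minus sign, so
\[
c(\nu)\geq c(\Lambda+k\xi)=c(\Lambda)+2k(\Lambda,\xi).
\]
The equality uses $(\xi,\xi)=(\rho,\xi)=0$, which holds because $-\xi$ is an isotropic simple root. By Proposition~\ref{prop:crit}, condition \eqref{eq:necxi} is sufficient.

\paragraph{$F(4)_{\rm II}$, and $D(2,1;s)$ with $s>0$.} Write $\kk=\CC\sH\oplus\mm\oplus\spl(2)$, where the last factor carries the spin $J$. Then $\mm\simeq\syp(r)$, with $r=4$ and $r=2$ respectively. Let $\mathsf T\in\hh$ have eigenvalue $E-J$. Its centraliser is the algebra $\lv\simeq\osp(2|r)\oplus\CC\mathsf T$ of Section~\ref{sec:plaq}. Its lowest eigenspace $X\subset L(\Lambda)$ is the irreducible $\lv$-module of highest weight $\Lambda$. Assume that the plaquette constraints hold.

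We first show that $X$ is positive-definite. With the form $-B$, the algebra $[\lv,\lv]$ is the $*$-algebra $\osp(2^*|r)$ of Table~\ref{tab}. Its roots of degree $\frac12$ are the $-\alpha_i$, and the highest of them is $-\alpha_r$. For the corresponding positive system, $X$ has the highest weight $\Lambda_r$ of \eqref{eq:refl}. Its label $\lambda_1-h_1$ is a positive multiple of $(\Lambda_r,\alpha_r)=\frac12f_r\geq0$. By Theorem~\ref{th:N} with $n=1$, the module $X$ is unitary. Its invariant form is unique up to scale, so the form inherited from $L(\Lambda)$ is positive-definite.

The raising operator of the last $\spl(2)$ lowers $\mathsf T$. Hence an $\mm$-highest vector $w\in X$ of weight $\nu'$ is $\kk$-highest. Each $e_\alpha^*w$ in \eqref{eq:cas} lies in $X$, and therefore
\begin{equation}\label{eq:inX}
c(\nu')\geq c(\Lambda).
\end{equation}

Let $\mathfrak u$ be the span of the root vectors that raise $\mathsf T$. As a module of $\mm+\hh$, the space $L(\Lambda)$ is a quotient of $\mathcal U(\mathfrak u)\otimes X$. So every $\kk$-type is $\nu=\nu'+\eta$, with $\nu'$ as above and $\eta$ a sum of roots of $\mathfrak u$. Let $k\geq0$ be the energy of $\eta$. Inspection of the roots shows that each $\mm$-coordinate of $\eta$ is at least $-k$, and that its $J$-coordinate is non-positive. In the two cases
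\begin{align*}
c&=E(E-1)+a(a+3)+b(b+1)-3J(J+1),\\
c&=E(E+1)+s\,j(j+1)-(1+s)J(J+1).
\end{align*}
The spin $J$ of $\nu$ lies between $0$ and that of $\nu'$, so the last term does not decrease from $\nu'$ to $\nu$. The other terms are convex. With primes marking the coordinates of $\nu'$, we obtain respectively
\begin{equation}\label{eq:out}
c(\nu)-c(\nu')\geq k\big[2(E'-a'-b')-5\big],\qquad
c(\nu)-c(\nu')\geq k\big[2(E'-sj')+1-s\big].
\end{equation}

The difference $\nu'-\Lambda$ is a sum of distinct $\alpha_i$. For $F(4)_{\rm II}$, only $\alpha_1$ lowers $E-a-b$, and it does so by $\frac12$. If $\beta\geq3$, then $E'-a'-b'\geq\frac52$. For $D(2,1;s)$, only $\alpha_1$ can lower $E-sj$, and by less than $\frac s2$. If $\beta\geq1$, then $E'-sj'\geq\frac s2$. In both cases \eqref{eq:inX} and \eqref{eq:out} give $c(\nu)\geq c(\Lambda)$.

There remain the last alternatives in \eqref{eq:necD} and \eqref{eq:necF}. For them $\Lambda$ is orthogonal to all roots of $\lv$, so $X$ is one-dimensional and $\nu'=\Lambda$. The $\mm$-terms of $c$ vanish at $\Lambda$ and cannot decrease. Either $\Lambda=0$, or $E>\frac12$ and the energy term does not decrease either. Proposition~\ref{prop:crit} now gives the following.

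\begin{theorem}\label{th:exc}
The unitary weights of the exceptional algebras are exactly these:
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{ll}
$D(2,1;s)$, $-\frac12\leq s<0$: & $E\geq|s|j+(1+s)J$;\\
$D(2,1;s)$, $s>0$: & $E\geq s(j+1)+(1+s)J$, or $j=0$ and $E=(1+s)J$;\\
$G(3)$: & $E\geq\frac14(2m_1+3m_2)$;\\
$F(4)_{\rm I}$: & $E\geq\frac13(h_1+h_2+h_3)$;\\
$F(4)_{\rm II}$: & $E\geq a+b+3J+4$, or $b=0$ and $E=a+3J+3$,\\
& or $a=b=0$ and $E=3J$.
\end{tabular}
\end{center}
Here $m_1,m_2$ are the Dynkin labels of $G_2$, with $\mathbf 7=[1,0]$.
\end{theorem}

\subsection{$\sq(n)$}

We use two published facts about the irreducible $\qq(n)$-module $L_\qq(\lambda)$.
\begin{itemize}
\item If $\lambda$ is a strict partition padded with zeros, then $L_\qq(\lambda)$ is a summand of a tensor power of $\CC^{n|n}$ \cite{Ser}. In particular it is unitary.
\item If $\lambda_i-\lambda_{i+1}\in\Z_{>0}$ for all $i$, and $\lambda_i+\lambda_j\neq0$ for $i\neq j$, then \cite{Pen}
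\begin{equation}\label{eq:pen}
\operatorname{ch}L_\qq(\lambda)=\dim L_\qq(\lambda)_\lambda\,\sum_{w\in S_n}w\Big(e^\lambda\prod_{i<j}\frac{1+e^{\delta_j-\delta_i}}{1-e^{\delta_j-\delta_i}}\Big).
\end{equation}
For $\lambda_n=0$ this is also the character formula of \cite{Ser}.
\end{itemize}

Both facts pass to $\sq(n)$. Indeed, let $L'\subset L_\qq(\lambda)$ be an irreducible $\sq(n)$-submodule. Since $\sq(n)$ is an ideal and $\gF(1)^2$ is a scalar, $L_\qq(\lambda)=L'+\gF(1)L'$. Moreover $\gF(1)$ induces an odd homomorphism from $L'$ onto $L_\qq(\lambda)/L'$. All composition factors are thus isomorphic to $L'$ up to parity, and $L'\simeq L(\lambda)$. Consequently $L(\lambda)$ is unitary for strict partitions, and \eqref{eq:pen} holds with $L$ in place of $L_\qq$.

Now fix integers $\mu_1>\ldots>\mu_n=0$ and put $\lambda=\mu+t\mathbf 1$. On $\Pi$ write $q_\lambda(x)=x\cdot A_tx$, so that $A_t=A_0+t$. Condition \eqref{eq:necq} reads $t\geq t_0$, where $-t_0$ is the smallest eigenvalue of $A_0$. The eigenvectors of $A_0$ have coordinates $1/(\mu_i+z)$, where $z$ runs over the $n-1$ roots of $\sum_i1/(\mu_i+z)=0$. The corresponding eigenvalues are $-z$. Hence $t_0$ is the largest critical point of $\prod_i(z+\mu_i)$, and $t_0<0$.

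Let $S$ be an irreducible graded module of the Clifford algebra of the Euclidean space $\Pi$, with Hermitian generators $\Gamma(x)$. For $t\geq t_0$, let $\gF(x)$ act on $S$ as $\Gamma(A_t^{1/2}x)$, and let $\hh$ act by $\lambda$. Induce from the Borel subalgebra to $\sq(n)$. The underlying space of the induced module does not depend on $t$, and its invariant Hermitian form is continuous in $t$.

For $t>t_0$, the space $S$ is irreducible, so the quotient by the radical of the form is $L(\lambda)$. Also $q_\lambda$ is positive-definite on $\Pi$, so $\lambda_i+\lambda_j>0$ for $i\neq j$ and \eqref{eq:pen} applies. It shows that the rank of the form on each weight space is constant for $t\in(t_0,\infty)$. A continuous family of Hermitian matrices of constant rank has constant signature.

At $t=1$ the weight $\lambda$ is a strict partition, and the form is positive semi-definite. It is therefore positive semi-definite for all $t>t_0$, and by continuity at $t=t_0$. At that point the quotient by the radical is a finite-dimensional unitary module with highest weight $\lambda$, so it has $L(\lambda)$ as a summand. Together with Section~\ref{sec:necq}, this proves the following.

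\begin{theorem}\label{th:q}
The unitary dual of compact $\sq(n)$, $n\geq3$, consists of the modules $L(\lambda)$ such that either
\begin{itemize}
\item[(a)] $\lambda$ is a strict partition padded with zeros, or
\item[(b)] $\lambda=\mu+t\mathbf 1$, where $\mu_1>\ldots>\mu_n=0$ are integers and the real number $t$ is at least the largest root of $\frac{d}{dz}\prod_{i=1}^n(z+\mu_i)$.
\end{itemize}
\end{theorem}

\noindent{\it Example:} For $n=3$ and $\mu=(2,1,0)$, the bound is $t\geq-1+1/\sqrt3$.

\subsection{All simple Lie superalgebras}

For the remaining series we quote the theorem of G\"unaydin and Volin \cite[Section 5]{GV}. The unitary dual of $\su(p,q|m)$ is labelled by tuples $[\mu_L,\tau,\mu_R;\beta_L,\beta_R]$. Here $\mu_L,\tau,\mu_R$ are partitions with fewer than $p,m,q$ rows respectively, and
\begin{equation}\label{eq:GV}
\beta_L\in\W_p(\mu_L),\qquad\beta_R\in\W_q(\mu_R).
\end{equation}
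The left labels are omitted if $p=0$, and the right labels if $q=0$. Combining this with Proposition~\ref{prop:list} and the preceding theorems, we arrive at the main result.

\begin{theorem}\label{th:main}
Let $\sm$ be any finite-dimensional simple Lie superalgebra with non-zero odd part, equipped with any $*$-operation. The non-trivial members of its projective unitary dual are exactly the pull-backs, along surjective $*$-homomorphisms $\hat\sm\to\g$, of the non-trivial modules in the following list:
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{ll}
$\g=\su(p,q|m)$: & the tuples satisfying \eqref{eq:GV};\\
$\g=\osp(1|2n,\R)$: & $L(\lambda)$ with $2\lambda_n-\ell(\mu)\in\W_n(\mu)$;\\
$\g=\osp(2|2n,\R)$: & $L(\lambda;h)$ with $\lambda_n-h\in\W_n(\mu)$ and $\lambda_n+h\in\W_n(\mu)$;\\
$\g=\osp(N|2n,\R)$, $N\geq3$, or $\osp(2n^*|N)$: & $L(\lambda;h)$ with $\lambda_n-h_1\in\W_n(\mu)$;\\
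$\g=D(2,1;s)$, $G(3)$, $F(4)_{\rm I}$, $F(4)_{\rm II}$: & the modules of Theorem~\ref{th:exc};\\
$\g=\sq(n)$, compact, $n\geq3$: & the modules of Theorem~\ref{th:q}.
\end{tabular}
\end{center}
The ordinary unitary dual consists of the members on which the centre of $\hat\sm$ acts by zero.
\end{theorem}

\section{Conclusions and remarks}

Theorem~\ref{th:main} extends the classification of \cite{GV} from one series to the whole of Kac's list, central extensions included. We close with a comparison of the methods.

{\it Plaquette constraints.} They turn out to be sufficient for every algebra of Table~\ref{tab} that has an isotropic root. A single chain of odd reflections is enough, except that $\osp(2|2n,\R)$ needs two. For $\osp(1|2n,\R)$, the chain $U_0,U_1,\ldots$ of Section~\ref{sec:nec1} takes their place.

{\it Deformed Fock spaces.} G\"unaydin and Volin expected their construction to give the complete unitary dual of other algebras with an oscillator realisation. Theorem~\ref{th:N} confirms this for all orthosymplectic algebras other than $\osp(1|2n,\R)$ and $\osp(2|2n,\R)$. For $\osp(2|2n,\R)$ the construction cannot be complete as it stands. The charge $h$ is a fermion bilinear, so it stays in $\frac12\Z$ however the bosonic Fock space is deformed, whereas Theorem~\ref{th:12} allows every real $h$.

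{\it The queer series.} Its bound comes from the Clifford algebra on the highest-weight space, and no descendant imposes a further condition. This is why it is not linear in the weight. The modules with $t_0\leq t<0$ do not come from unitary modules of compact $\qq(n)$, because there $\gE_{nn}=\gF_{nn}^2$ is non-negative.

\appendix
\section{Technical details: proof of Proposition~\ref{prop:list}}\label{app}

\subsection{A compact Cartan subalgebra}

Let $\g$ be the image of $\hat\sm$ in a non-trivial irreducible unitary module. Every proper ideal of $\hat\sm$ is central. So $\g$ is a central extension of $\sm$, and the ideal $\g_{\bar1}+[\g_{\bar1},\g_{\bar1}]$ is all of $\g$. By Dixmier's lemma the centre acts by scalars.

Following \cite{NS}, consider the convex cone $C$ generated by the $[x,x]$ with $x$ odd and Hermitian. It spans the Hermitian part of $\g_{\bar0}$. Each $[x,x]$ with $x\neq0$ is a non-zero positive operator. So, for a fixed norm on $\g_{\bar1}$, zero is not in the convex hull of $\{[x,x]:|x|=1\}$. Hence there is a real functional $\omega$ with $\omega([x,x])\geq|x|^2$. It follows that
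\begin{equation}\label{eq:omega}
\omega([x,x^*])>0\quad\text{for every odd }x\neq0 .
\end{equation}

Choose a regular element $y$ of $\g_{\bar0}$ in the interior of $C$. The odd Hermitian $x$ with $y-[x,x]\in C$ form a bounded neighbourhood of zero. If $a$ is even, Hermitian and commutes with $y$, the group $\exp(\mathrm it\operatorname{ad}a)$ preserves this neighbourhood. It is then bounded on $\g_{\bar1}$, and so on $\g$. Thus $\operatorname{ad}a$ is diagonalisable with real eigenvalues.

Taking $a=y$ shows that the Cartan subalgebra $\hh\subset\g_{\bar0}$ defined by $y$ is the centraliser of $y$. It is spanned by Hermitian elements, so it is abelian and acts diagonalisably. Moreover $*$ exchanges the root spaces of $\alpha$ and $-\alpha$. Cartan subalgebras are conjugate, so we may take $\hh$ to be the standard one. We now go through Kac's list \cite{Kac}.

\subsection{Cartan and strange series}

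Opposite roots must have equal multiplicities. This fails for the periplectic algebras, whose odd part $S^2V\oplus\bigwedge^2V^*$ is not self-dual over $\spl(V)$ when $\dim V\geq3$. It also fails for $W(n)$, $n\geq3$, and for $S(n)$ and $\widetilde S(n)$, $n\geq4$. In these algebras the weight of $\partial/\partial\xi_1$ has multiplicity one, while the opposite weight has multiplicity at least $n-1$, $n-2$ and $n-2$ respectively.

For $H(n)$, $n\geq5$, use isotropic Grassmann coordinates $\xi_i,\eta_i$. A Cartan subalgebra of the even part is spanned by products of the Hamiltonians $\xi_i\eta_i$. It contains the non-zero ad-nilpotent element $\xi_1\eta_1\xi_2\eta_2$, which contradicts diagonalisability.

Let $\sm=\psq(n)$. An even central extension splits over $\spl(n)$, so it is given by an invariant symmetric form on the odd part. Such a form is unique up to scale, and hence $\hat\sm=\sq(n)$. Since $*$ reverses roots, on $\spl(n)$ it is equivalent to $a\mapsto a^\ddagger=\eta a^\dagger\eta$, with $\eta$ a diagonal matrix of signs. By Schur's lemma, $\gF(x)^*=\zeta\gF(x^\ddagger)$ for a constant $\zeta$. The last bracket in \eqref{eq:queer} gives $\zeta^2=1$ and $\gE(1)^*=\gE(1)$.

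The automorphism $\gE(a)\mapsto-\gE(a^T)$, $\gF(x)\mapsto\mathrm i\gF(x^T)$ reverses $\zeta$, so we may take $\zeta=1$. If $\eta$ is indefinite, choose $v\neq0$ with $v^\dagger\eta v=0$. Then $\gF(vv^\dagger\eta)$ is Hermitian and has square zero, contrary to \eqref{eq:omega}. Only the compact form remains.

\subsection{Basic classical series}

By \cite{IK}, $\hat\sm=\sm$ unless $\sm=\psl(n|n)$. In that case $\hat\sm=\spl(n|n)$ for $n\geq3$, and $\hat\sm$ has a three-dimensional centre for $n=2$.

For $n=2$, the odd part is $\CC^2\otimes\CC^2\otimes Y$ with $\dim Y=2$. The central charges define a symmetric form $z$ on $Y$. If $z$ is non-degenerate, then $\g\simeq\spl(2|2)$. If $z$ has rank one, then $\CC^2\otimes\CC^2\otimes\ker z$ is abelian. It is also $*$-stable, being the radical of the central part of the bracket, and this contradicts \eqref{eq:omega}. If $z=0$, the module factors through the quotient of $\hat\sm$ by any $*$-stable hyperplane of the centre. A generic such quotient is $\spl(2|2)$.

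In type $A$ we may thus work with $\spl(n|m)$. By \eqref{eq:omega}, the two abelian halves of its odd part are not $*$-stable, so $*$ exchanges them. Since $*$ also reverses roots, a rescaling gives $\gE_{ij}^*=\pm\gE_{ji}$. These are the algebras $\su(p,q|r,s)$, and by \cite[Proposition 1]{GV} one of $p,q,r,s$ vanishes.

In the remaining cases root spaces are one-dimensional, and the invariant form $B$ is unique up to scale. Choose its phase so that $B(x,y^*)$ is Hermitian. For an odd root $\alpha$, let $\sigma(\alpha)=-\sigma(-\alpha)$ be the sign of $B(e_\alpha,e_\alpha^*)$. Since $[e_\alpha,e_\alpha^*]=B(e_\alpha,e_\alpha^*)\st_\alpha$, inequality \eqref{eq:omega} gives
\[
\sigma(\alpha)=\operatorname{sign}\omega(\st_\alpha).
\]
So $\Phi=\{\alpha:\sigma(\alpha)=1\}$ lies in an open half-space.

For an even root $\gamma$, put $\chi(\gamma)=1$ if $\gamma$ is compact and $\chi(\gamma)=-1$ otherwise. On an irreducible finite-dimensional module, an invariant Hermitian form is definite for $\su(2)$ and alternates in sign along the weights for $\su(1,1)$. Therefore
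\begin{equation}\label{eq:string}
\sigma(\alpha+\gamma)=\chi(\gamma)\sigma(\alpha)\quad\text{whenever $\alpha$ and $\alpha+\gamma$ are odd roots.}
\end{equation}

\paragraph{Orthosymplectic algebras.} The odd roots are $\pm\delta_i\pm\epsilon_a$, where $\delta_i$ refers to the symplectic factor. We include $\epsilon_0=0$ if the orthogonal factor is $\so(N)$ with $N$ odd. After changing signs of the labels, $x_i=\omega(\st_{\delta_i})$ and $y_a=\omega(\st_{\epsilon_a})$ are non-negative, so $\sigma(\delta_i+\epsilon_a)=1$. By \eqref{eq:string} with $\gamma=2\delta_i$, the sign of $x_i-y_a$ does not depend on $a$. By \eqref{eq:string} with $\gamma=\delta_i-\delta_j$, it does not depend on $i$. The positive sign gives the first row of Table~\ref{tab}. The negative sign requires $N$ to be even, and gives the second row after exchanging the names $\delta$ and $\epsilon$.

\paragraph{$G(3)$.} The odd roots are $\pm\delta+w$, with $w$ a weight of $\mathbf 7$, and we may assume $\sigma(\delta)=1$. Taking $w=0$ in \eqref{eq:string} gives $\chi(2\delta)=-1$. So $\delta+w$ and $-\delta+w$ have opposite signs for every $w$. Since $\omega(\st_\delta)>0$, we get $\Phi=\{\delta+w\}$.

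\paragraph{$F(4)$ and $D(2,1;s)$.} The odd roots are $\frac12\sum x_i\gamma_i$, with $x_i=\pm1$ and with four, respectively three, orthogonal even roots $\gamma_i$. By \eqref{eq:string}, $\sigma$ is a monomial in the $x_i$ up to sign, and its degree is odd. In degree three the elements of $\Phi$ would sum to zero, which is impossible. So $\sigma=\pm x_i$ for some $i$, which gives the remaining rows. The parameter $s$ is real because $B$ is real on the Hermitian part of $\hh$. Exchanging the two compact factors, we may take $s\geq-\frac12$.

\medskip
In every case $\Phi$ is the set of roots of $\g_{1/2}$. Replacing $B$ by $-B$ reverses $\Phi$ and $\sH$, so $B$ can be normalised as in the table. Every even root is a difference of two odd ones. By \eqref{eq:string}, the compact roots are thus exactly those of $\kk$. The roots $\gamma$ of $\g_1$ are non-compact and satisfy $(\gamma,\gamma)>0$, so $B(e_\gamma^*,e_\gamma)<0$. For $\alpha\in\Phi$ we have $B(e_\alpha^*,e_\alpha)=-B(e_\alpha,e_\alpha^*)<0$. This gives the stated normalisation.

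Finally, two $*$-operations with the same $B$ and $\Phi$ differ by an automorphism that multiplies the root vectors by positive numbers. Its positive square root intertwines them. So each row of the table describes a single $*$-algebra. \qed

\end{document}
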